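# Explicit Two-Sided Product-Expanding Codes over Every Finite Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Product expansion is the property of tuples of classical codes that underlies good quantum LDPC codes, quantum locally testable codes and homological product codes. Quantum applications need it for the codes and their duals simultaneously. For three or more codes, this was known only over fields that grow with the block length. We construct such tuples over every fixed finite field, including $\mathbb F_2$, for any fixed number of codes, at every rate and every large length, in deterministic polynomial time. As a consequence, there are asymptotically good $D$-fold homological products of qubit codes for every $D$, as conjectured by Bravyi and Hastings.

## 1. Introduction

### 1.1 The problem

Let $C_i\subseteq F^{X_i}$, $i\in[D]$, be linear codes over a field $F$, with lengths $n_i=|X_i|$. An *$i$-line* of the grid $X_1\times\dots\times X_D$ is obtained by fixing all coordinates but the $i$-th. Let $C_i^{(i)}$ be the space of arrays whose restriction to every $i$-line lies in $C_i$, and put
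$$C_1\boxplus\dots\boxplus C_D=\sum_i C_i^{(i)}=(C_1^\perp\otimes\dots\otimes C_D^\perp)^\perp .$$

Write $|a|$ for the Hamming weight of an array $a$. Write $\|a\|_i$ for $n_i$ times the number of $i$-lines on which $a$ is nonzero. A *decomposition* of $c$ is an expression $c=\sum_i a_i$ with $a_i\in C_i^{(i)}$. Its *cost* is $\sum_i\|a_i\|_i$.

The tuple is **$\rho$-product-expanding** if every $c\in\boxplus_iC_i$ has a decomposition of cost at most $|c|/\rho$ [KP22]. It is **two-sided** $\rho$-product-expanding if $(C_i^\perp)_i$ has this property too.

The problem is whether two-sided product-expanding tuples exist over a fixed field, with $\rho$ independent of the length.

### 1.2 Previous results

For $D=2$, random codes over a fixed field work [KP22, DHLV]. For $D\ge3$, the best results we know are as follows.

| Source | Codes | $D$ | Field size | Two-sided | Explicit |
|---|---|---|---|---|---|
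| Kalachev–Panteleev [KP25] | random | any | $2^{(n+1)^D}$ | yes | no |
| Chattopadhyay–Ringach–Spooner [CRS] | random | any | a prime $O(2^{n^D}n^D\log n)$ | yes | no |
| Li–Li–Liu [LLL] | punctured Reed–Solomon | any | exponential | yes | no |
| Gay–Jeronimo [GJ]; see also [CHLT] | special Reed–Solomon | any | grows with $n$ | yes | yes |
| Kalachev–Panteleev [KP25] | locally testable | any | fixed | no | yes |
| Ding–Hsieh [DH] | low-rate algebraic-geometry | 3 | fixed, non-prime, $\ge512$ | no | yes |
| **This paper** | | **any** | **any fixed size** | **yes** | **yes** |

Bravyi and Hastings [BH] showed that the homological product of two random qubit codes is asymptotically good. They conjectured that good higher products exist. Golowich and Guruswami [GG, §4.2] proved this over exponentially large alphabets, and posed the problem of product expansion over smaller ones. The fixed-field result of [DH] leaves open two-sided tuples, mixed tuples of codes and duals, and four or more directions.

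### 1.3 New results

Call $(E_i)_{i\in I}$ **$\kappa$-hereditary** if $(C_i)_{i\in J}$ is $(1/\kappa)$-product-expanding for every nonempty $J\subseteq I$ and all subcodes $C_i\subseteq E_i$. "Explicit" means computable deterministically in time polynomial in the length.

**Theorem 1.** Fix a finite field $F$, an integer $D\ge1$ and $0<\delta<1/2$. There are constants $\kappa,n_0$ and explicit codes
$$L_{i,n}\subseteq U_{i,n}\subseteq F^n\qquad(i\in[D],\ n\ge n_0)$$
with $\dim L_{i,n}\le\delta n$ and $\dim U_{i,n}\ge(1-\delta)n$, such that the following holds. For all $n_1,\dots,n_D\ge n_0$ and all choices $G_i\in\{U_{i,n_i},L_{i,n_i}^\perp\}$, the tuple $(G_i)_i$ is $\kappa$-hereditary.

In particular, take any codes $C_i$ with $L_{i,n_i}\subseteq C_i\subseteq U_{i,n_i}$. Their rates can be chosen freely in $[\delta,1-\delta]$. Then all $2^D$ tuples whose $i$-th entry is $C_i$ or $C_i^\perp$ are $(1/\kappa)$-product-expanding. For $D\ge3$, even the existence of two-sided tuples over a fixed field is new.

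Over a fixed extension field we also obtain the multiplication property used for transversal gates. Let $A*B$ denote the span of the pointwise products of words of $A$ and $B$, and let $A^{*k}$ denote the $k$-fold product.

**Theorem 2.** Fix $F,D,\delta$ as above and $k\ge1$. There are a finite extension $K/F$ and $\rho>0$ such that, for $i\in[D]$ and all large $n$, there is an explicit code $R_{i,n}$ over $K$ with the following properties.

- Its length lies in $[(1-\delta)n,n]$, it contains the all-ones word, and $\dim R_{i,n}^{*k}\le\delta n$.
- Whenever $R_{i,n_i}\subseteq C_i\subseteq R_{i,n_i}^{*k}$ for all $i$, all $2^D$ tuples whose $i$-th entry is $C_i$ or $C_i^\perp$ are $\rho$-product-expanding.

The next result answers the central question of [DH] in every dimension and over every field.

**Theorem 3.** For every finite field $F$ and every $D$, there are $\rho>0$ and an explicit infinite family of codes $C$ over $F$ such that the $D$-tuple $(C,\dots,C)$ is $\rho$-product-expanding, and $C^\perp$ has rate and relative distance bounded away from zero.

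**Corollary 4.** Fix $D$ and $0<\delta<1/2$. There is $\rho>0$ such that for all large $n$ there are explicit $\partial_1,\dots,\partial_D\in\mathbb F_2^{n\times n}$ with $\partial_i^2=0$ whose homological product is a CSS code on $N=n^D$ qubits with

- at least $(1-2\delta)^DN$ logical qubits,
- distance at least $\rho^DN$, and
- stabilizer weight at most $DN^{1/D}$.

Our expansion constants are very small, and we have not optimized them. We do not settle whether *uniformly random* codes over a fixed field are product-expanding for $D\ge3$.

### 1.4 The idea

The field in [KP25] is exponentially large because one determinant must be nonzero for each of exponentially many subsets $M$ of the grid. Alrabiah, Guo, Guruswami, Li and Zhang [AGGLZ] overcame the same obstacle in list decoding. They showed that a little slack in the parameters forces a single rank failure to entail linearly many, and that so many simultaneous failures can be excluded over a much smaller field.

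Their union bound is not available here. Over a fixed field, the codes contain only $O(n^2)$ random bits, against $2^{\Omega(n^D)}$ sets $M$. We use their principle deterministically instead.

1. We build low-rate spaces of parity checks that depend, with bounded degree, on boundedly many parameters. For each $M$ that is sparse on lines, some setting of the parameters gives rank at least $\frac34|M|$ on $M$.
2. We spend the slack by replacing each space of checks with its square. A single dependency with support $M$ then forces the original rank down to at most $|M|/2$.
3. Such a drop makes a determinant of degree $O(|M|)$ vanish to order $\Omega(|M|)$ at every Galois conjugate of a parameter. An extension of large constant degree excludes this for all $M$ at once.

Several ingredients have precedents. Counting multiplicities of a determinant at related points comes from the subspace designs of Guruswami and Kopparty [GK]. A separate specialization for each $M$ is used in [CRS]. Covering by heavy lines and passing to subcodes follow [KP25]. Gay and Jeronimo [GJ] derive product expansion of Reed–Solomon codes from interpolation using regularity bounds; we use a partition of unity that works for arbitrary codes. The passage from product expansion to quantum distance is due to [GG].

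Apart from textbook facts, our only external input is Fact 11, on the Garcia–Stichtenoth tower.

## 2. Conventions

For $J\subseteq[D]$ put $X_J=\prod_{i\in J}X_i$, so $X_\emptyset$ is one point. A set $M\subseteq X_J$ is **$\varepsilon$-sparse** if, for each $i\in J$, every $i$-line contains at most $\varepsilon n_i$ of its points. A space of functions **interpolates** $M$ if its restriction to $M$ contains all functions on $M$.

We use the following elementary facts.

- We have $(\bigotimes_iA_i)*(\bigotimes_iB_i)=\bigotimes_i(A_i*B_i)$. If $A$ contains the all-ones word $\mathbf 1$, then $A^{*k}\subseteq A^{*(k+1)}$.
- A linear map $P$ on $F^{X_j}$ acts on arrays, one $j$-line at a time. It preserves $C_i^{(i)}$ for $i\ne j$, and $|Pa|\le\|Pa\|_j\le\|a\|_j$. Maps in different directions commute.
- Rescaling the coordinates of the codes by nonzero scalars preserves product expansion.
- *(Slicing.)* Suppose $(C_i)_{i\ne j}$ is $\rho$-product-expanding. Then each $r\in\sum_{i\ne j}C_i^{(i)}$ has a decomposition of cost at most $|r|/\rho$ that uses only directions $i\ne j$. To see this, decompose each slice $x_j=\text{const}$ separately.

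## 3. Interpolation on sparse sets

Let $K_0$ be a finite field and $0<\varepsilon<1$. A **$(b,\varepsilon)$-base** on $X$ consists of a code $A\subseteq K_0^X$ containing $\mathbf 1$ and a colouring $\omega:X\to[b]$, such that $A$ interpolates every colour class and every set of size at most $\varepsilon|X|$.

Fix $(b,\varepsilon)$-bases $(A_i,\omega_i)$ on $X_i$ for $i\in[D]$. Fix an integer $s\geq 1$ with
$$s\le|K_0|,\qquad(1+b/s)^D\le b/4.\tag{1}$$
Let $m=4Ds$, and let $K_0\subset K_1\subset\dots\subset K_{Db}=K$ be a tower of extensions, each of degree $m$. For $i\in[D]$ and $\gamma\in[b]$, choose any $\theta_{i,\gamma}$ such that
$$K_j=K_{j-1}(\theta_{i,\gamma}),\qquad\text{where }j=(i-1)b+\gamma.\tag{2}$$

For $t\in K^{D\times b}$, define $y_i\in K^{X_i}$ by $y_i(x)=t_{i,\omega_i(x)}$. Put
$$W_i(t)=\operatorname{span}_K\{f\,y_i^e:\ f\in A_i^{*2^D},\ 0\le e<s\},\qquad V_i=W_i(\theta)^{*2}.$$
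Both spaces contain $\mathbf 1$. Write $W(t)=\bigotimes_iW_i(t)$.

**Proposition 5.** The space $\bigotimes_iV_i$ interpolates every $\varepsilon$-sparse subset of $X_{[D]}$.

We first find a good setting of the parameters for one set.

**Lemma 6.** For every $\varepsilon$-sparse $M\subseteq X_{[D]}$ there is $z\in K_0^{D\times b}$ with $\dim W(z)|_M\ge\frac34|M|$.

*Proof.* Let $\mathcal A=\bigotimes_iA_i$, and let $v_x\in\mathcal A^*$ be evaluation at the grid point $x$. For a set $N$ of grid points, put
$$\operatorname{cl}(N)=\{x:\ v_x\in\operatorname{span}(v_{x'}:x'\in N)\}.$$
Thus $x\notin\operatorname{cl}(N)$ exactly when some $f\in\mathcal A$ has $f(x)=1$ and $f|_N=0$.

*Step 1: closures are small.* We first observe:

$(\ast)$ Let $M'\subseteq M$ and $j\in[D]$. If the colour $\omega_i(x_i)$ is constant on $M'$ for each $i\ne j$, then the $v_x$, $x\in M'$, are linearly independent.

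Indeed, fix $x\in M'$. For $i\ne j$, choose $f_i\in A_i$ equal to $1$ at $x_i$ and $0$ on the rest of its colour class. Their product vanishes on all points of $M'$ outside the $j$-line through $x$. That line has at most $\varepsilon n_j$ points of $M'$, so some $f_j\in A_j$ is $1$ at $x$ and $0$ at the others. Then $\bigotimes_i f_i$ restricts on $M'$ to the indicator of $x$. This proves $(\ast)$.

For nonempty $J\subseteq[D]$ and $\tau\in[b]^{[D]\setminus J}$, let
$$M_\tau=\{x\in M:\ \omega_i(x_i)=\tau_i\text{ for all }i\notin J\}.$$
Fixing the colours in all but one direction of $J$ splits $M_\tau$ into $b^{|J|-1}$ sets as in $(\ast)$. Each has at most $|N|$ points in $\operatorname{cl}(N)$. Hence, for every $N$,
$$|M_\tau\cap\operatorname{cl}(N)|\le b^{|J|-1}|N|.\tag{3}$$

*Step 2: hash the colours.* Fix $Z\subseteq K_0$ of size $s$, and choose all $z_{i,\gamma}$ independently and uniformly from $Z$. For $x\in M$ with colours $\gamma_i=\omega_i(x_i)$, and for $J\subseteq[D]$, define
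$$B_i(x)=\{\gamma\ne\gamma_i:\ z_{i,\gamma}=z_{i,\gamma_i}\},$$
$$N_J(x)=\{x'\in M:\ \omega_i(x_i')\in B_i(x)\text{ for }i\in J,\ \ \omega_i(x_i')=\gamma_i\text{ for }i\notin J\}.$$
Call $x$ *good* if $x\notin\operatorname{cl}(N_J(x))$ for every nonempty $J$.

For comparison, let $B_1,\dots,B_D\subseteq[b]$ be independent random sets, each containing every colour independently with probability $1/s$. For fixed $x$, the tuple $(B_i(x))_i$ has the same distribution as $(B_i\setminus\{\gamma_i\})_i$.

Fix $J\ne\emptyset$ and $\tau$, and let
$$N_\tau=\{x'\in M_\tau:\ \omega_i(x_i')\in B_i\text{ for }i\in J\}.$$
This set does not depend on $x$. Since closure is monotone, (3) gives
$$\sum_{x\in M_\tau}\Pr[x\in\operatorname{cl}(N_J(x))]\le\mathbb E\,|M_\tau\cap\operatorname{cl}(N_\tau)|\le b^{|J|-1}\,\mathbb E|N_\tau|=\frac{b^{|J|-1}}{s^{|J|}}|M_\tau|.$$
Summing over $\tau$ and $J$, the expected number of points that are not good is at most $(1+b/s)^D|M|/b\le|M|/4$. Fix $z$ with at least $\frac34|M|$ good points.

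*Step 3: isolate the good points.* Let $x$ be good. Choose the following functions.

- For $J\ne\emptyset$, take $f_J\in\mathcal A$ equal to $1$ at $x$ and $0$ on $N_J(x)$.
- Using $(\ast)$, take $f_\emptyset\in\mathcal A$ equal to $1$ at $x$ and $0$ on $N_\emptyset(x)\setminus\{x\}$.
- For each $i$, take a polynomial $p_i$ of degree less than $s$ equal to $1$ at $z_{i,\gamma_i}$ and $0$ on the rest of $Z$.

The function
$$g(x')=\prod_{J\subseteq[D]}f_J(x')\ \prod_{i\in[D]}p_i\big(z_{i,\omega_i(x_i')}\big)$$
lies in $W(z)$, and $g(x)=1$. Suppose $x'\in M$ and $g(x')\ne0$. The second product forces $x'\in N_J(x)$ for some $J$. The first then forces $x'=x$. So $W(z)|_M$ contains the indicator of every good point. ∎

**Lemma 7.** Let $E(\theta)/E$ be an extension of finite fields of degree $m$. Let $B(t)$ be a matrix over $E[t]$ whose column $x$ has entries of degree at most $e_x$, where $e_x\geq 0$. For every $z\in E$,
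$$\operatorname{rank}B(\theta)\ge\operatorname{rank}B(z)-\frac1m\sum_xe_x.$$

*Proof.* Choose a square submatrix $B'$ of size $\operatorname{rank}B(z)$ that is nonsingular at $z$. Then $\Delta=\det B'\in E[t]$ is nonzero and has degree at most $\sum_xe_x$.

Let $h$ be the corank of $B'(\theta)$. After constant invertible column operations over $E(\theta)$, there are $h$ columns vanishing at $\theta$. So $(t-\theta)^h$ divides $\Delta$. Since $\Delta$ has coefficients in $E$, the same holds at all $m$ conjugates of $\theta$. Hence $mh\le\sum_xe_x$. ∎

*Proof of Proposition 5.* Suppose the conclusion fails. Then some nonzero array $T$, orthogonal to $\bigotimes_iV_i=W(\theta)^{*2}$, has $\varepsilon$-sparse support $M$. The bilinear form
$$(f,g)\mapsto\sum_{x\in M}T(x)f(x)g(x)$$
is nondegenerate on $K^M$ and vanishes identically on $W(\theta)|_M$. Therefore
$$\dim W(\theta)|_M\le|M|/2.\tag{4}$$

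The space $W(t)|_M$ is the row space of a matrix over $K_0[t]$ with entries
$$\prod_if_i(x_i)\,t_{i,\omega_i(x_i)}^{e_i}.$$
Columns are indexed by $x\in M$. Rows are indexed by $f_i$ in a basis of $A_i^{*2^D}$ and $0\le e_i<s$. Each column involves at most $D$ variables, each to degree at most $s-1$.

Start from the point $z$ of Lemma 6. Replace its coordinates by those of $\theta$ one at a time, in the order given by (2). At step $j$ all other variables have values in $K_{j-1}$, so Lemma 7 applies with $E=K_{j-1}$. The total loss of rank is at most $D(s-1)|M|/m<|M|/4$. Thus $\dim W(\theta)|_M>|M|/2$, contradicting (4). ∎

## 4. From interpolation to product expansion

In this section the field $K$ and the codes are arbitrary. The first lemma adapts the subcode argument of [KP25].

**Lemma 8.**

(a) Let $|I|=d\ge2$ and $C_i\subseteq E_i$ for $i\in I$. Suppose every $(d-1)$-element subtuple of $(E_i)$ is $\kappa$-hereditary. If $c\in\boxplus_iC_i$ has a decomposition of cost $w$ with respect to $(E_i)$, then it has one of cost at most $(1+\kappa)^dw$ with respect to $(C_i)$.

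(b) If every nonempty subtuple of $(E_i)_{i\in[D]}$ is $\rho$-product-expanding, then $(E_i)$ is hereditary with a constant depending only on $\rho$ and $D$.

*Proof.* (a) We treat one direction at a time. Suppose $c=\sum_ia_i$ with $a_i\in G_i^{(i)}$ and $G_i\in\{C_i,E_i\}$. Fix $j$, and let $P$ be a projection of $K^{X_j}$ onto $C_j$. Since $1-P$ kills $C_j^{(j)}$ and $c\in\boxplus_iC_i$,
$$r:=(1-P)a_j=(1-P)c-\sum_{i\ne j}(1-P)a_i\ \in\ \sum_{i\ne j}G_i^{(i)}.$$
By slicing, $r=\sum_{i\ne j}r_i$ with $r_i\in G_i^{(i)}$, at cost at most $\kappa|r|\le\kappa\|a_j\|_j$.

Replace $a_j$ by $Pa_j$, and each other $a_i$ by $a_i+r_i$. Now we may take $G_j=C_j$, and the cost has grown by a factor of at most $1+\kappa$.

(b) Use (a) and induction on the size of the subtuple. ∎

For $J\subseteq I$ and $x\in X_J$, the *flat* of $x$ is $\{x\}\times X_{I\setminus J}\subseteq X_I$.

**Lemma 9.** Let $|I|=d$ and $S\subseteq X_I$. There are $\varepsilon$-sparse sets $S_J\subseteq X_J$, for $J\subseteq I$, whose flats cover $S$ and satisfy
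$$\sum_J|S_J|\,|X_{I\setminus J}|\le\varepsilon^{-d}|S|.$$

*Proof.* Start with $S_I=S$ and all other sets empty. Whenever some $S_J$ has more than $\varepsilon n_j$ points on a $j$-line, delete them and add their common projection to $S_{J\setminus\{j\}}$. The flats still cover $S$.

Give each point of $S_J$ weight $\varepsilon^{d-|J|}|X_{I\setminus J}|$. The added point weighs $\varepsilon n_j$ times as much as each deleted point, so the total weight strictly decreases. There are finitely many states, so the process stops. The final weight is at most the initial weight $|S|$, which gives the bound. ∎

**Proposition 10.** Let $\mathbf 1\in V_i\subseteq K^{X_i}$ and $\varepsilon n_i\ge2^D$ for all $i\in[D]$. Suppose $\bigotimes_iV_i$ interpolates every $\varepsilon$-sparse set. Put $H_i=V_i^{*2^{D+1}}$. Then $(H_i^\perp)_i$ is hereditary with a constant depending only on $D$ and $\varepsilon$.

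*Proof.* Fixing the coordinates outside $J$ shows that $\bigotimes_{i\in J}V_i$ interpolates every $\varepsilon$-sparse subset of $X_J$.

Let $k_d=2^{d+1}-3$, so that $k_1=1$ and $k_d=k_{d-1}+2^d$. We show by induction that every $d$-element subtuple of $((V_i^{*k_d})^\perp)_i$ is $\kappa_d$-hereditary, for constants $\kappa_d$. The case $d=D$ implies the proposition.

For $d=1$, the code $V_i^\perp$ has no nonzero word of weight at most $\varepsilon n_i$. So $\kappa_1=1/\varepsilon$ works.

Now let $|I|=d\ge2$ and $C_i\subseteq(V_i^{*k_d})^\perp$ for $i\in I$. Put $E_i=(V_i^{*k_{d-1}})^\perp\supseteq C_i$. Proper subtuples are covered by induction. Let $c\in\boxplus_{i\in I}C_i$, and apply Lemma 9 to its support.

*Step 1: split $c$ into pieces on few flats.* For $J\subseteq I$ and $x\in S_J$, choose $\chi_{J,x}\in\bigotimes_{i\in J}V_i$ equal to $1$ at $x$ and $0$ on $S_J\setminus\{x\}$. Put
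$$\chi_{J,\star}=1-\sum_{x\in S_J}\chi_{J,x},$$
which vanishes on $S_J$. Regard all these as functions on $X_I$. They lie in $\bigotimes_{i\in I}V_i$.

For a family $\xi=(\xi_J)_{J\subseteq I}$ with $\xi_J\in S_J\cup\{\star\}$, define
$$c_\xi=c\cdot\prod_{J\subseteq I}\chi_{J,\xi_J}.$$
These arrays have three properties.

- They sum to $c$, because $\sum_{\xi_J}\chi_{J,\xi_J}=1$ for each $J$.
- Each lies in $\boxplus_iE_i$. Indeed, $c$ is orthogonal to $\bigotimes_iV_i^{*k_d}$, and the multiplier lies in $\bigotimes_iV_i^{*2^d}$.
- Each is supported on the at most $2^d$ flats of the points $\xi_J\ne\star$. Indeed, if $c_\xi(x)\ne0$, then $x_J\in S_J$ for some $J$. Then $\chi_{J,\xi_J}(x)\ne0$ forces $\xi_J=x_J$.

*Step 2: decompose each piece within its flats.* Fix $\xi$. Let $Y_i\subseteq X_i$ consist of the $i$-th coordinates of those $\xi_J\ne\star$ with $i\in J$. Since $|Y_i|\le2^d\le\varepsilon n_i$, we have $E_i\cap K^{Y_i}=0$. So there is a projection $P_i$ onto $E_i$ that kills $K^{Y_i}$.

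Because $c_\xi\in\boxplus_iE_i$, we have $\prod_i(1-P_i)c_\xi=0$. Telescoping gives
$$c_\xi=\sum_{i\in I}P_i\prod_{j\in I,\ j<i}(1-P_j)\,c_\xi.\tag{5}$$
Consider an array supported on the flat of $\xi_J$. The map $P_i$ kills it if $i\in J$, and keeps its support in that flat otherwise. So the $i$-th term of (5) lies in $E_i^{(i)}$ and is supported on flats with $i\notin J$.

*Step 3: add the pieces.* Summing (5) over $\xi$ gives $c=\sum_ia_i$ with $a_i\in E_i^{(i)}$. The array $a_i$ is supported on the flats of the sets $S_J$ with $i\notin J$. These flats are unions of $i$-lines, so Lemma 9 gives $\|a_i\|_i\le\varepsilon^{-d}|c|$.

By induction, Lemma 8(a) applies with $\kappa=\kappa_{d-1}$. It yields the claim with $\kappa_d=d\,\varepsilon^{-d}(1+\kappa_{d-1})^d$. ∎

## 5. The construction over a fixed extension field

**Fact 11** ([GS]; the algorithm is from [SAKSD]). Let $\ell$ be a prime power. For each $\nu\ge1$ there is a function field over $\mathbb F_{\ell^2}$ of genus at most $\ell^\nu$, with a rational place $P_\infty$ and $N_\nu=(\ell-1)\ell^\nu$ further rational places. For fixed $\ell\ge7$, the codes obtained by evaluating the Riemann–Roch spaces $\mathcal L(rP_\infty)$, $r<N_\nu$, at these places are explicit.

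**Lemma 12.** Let $\ell\ge7$ be a prime power, $b=\ell-1$ and $\varepsilon=\ell^{-2}$. For every $n\ge\ell^2$ there is an explicit $(b,\varepsilon)$-base $(A,\omega)$ on $[n]$ over $K_0=\mathbb F_{\ell^2}$ with $\dim A^{*k}\le8kn/b$ for all $k\ge1$.

*Proof.* Choose $\nu$ with $N_\nu\le n<N_{\nu+1}$. Let $A_0$ be the evaluation code of $\mathcal L(3\ell^\nu P_\infty)$. It contains $\mathbf 1$, and
$$\dim A_0^{*k}\le3k\ell^\nu+1\le4kN_\nu/b.$$
By Riemann–Roch it interpolates any $\ell^\nu$ places, since $3\ell^\nu-\ell^\nu$ is at least twice the genus. Colour its coordinates with $b$ classes of size $\ell^\nu$.

Let $A$ be the direct sum of $\lceil n/N_\nu\rceil\le2n/N_\nu$ copies of $A_0$, restricted to the first $n$ coordinates. The dimension bound follows. A colour class meets each copy in at most $\ell^\nu$ points. So does any set of size at most $\varepsilon n<\ell^\nu$. Hence $A$ interpolates both. ∎

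**Proposition 13.** Fix a finite field $F$, integers $D,k\ge1$ and $\eta>0$. There are a finite extension $K/F$, constants $\kappa,n_0$, and explicit codes $\mathbf 1\in H_{i,n}\subseteq K^n$ for $i\in[D]$ and $n\ge n_0$, such that:

1. $\dim H_{i,n}^{*k}\le\eta n$.
2. Let $\bar n_i\ge n_0$, let $X_i\subseteq[\bar n_i]$ have size at least $\bar n_i/2$, and let $\sigma_i\in\operatorname{Gal}(K/F)$. Then the tuple $\big((\sigma_iH_{i,\bar n_i}|_{X_i})^\perp\big)_i$ is $\kappa$-hereditary.

*Proof.* Let $\ell$ be a large power of $|F|$. Take $b,\varepsilon,K_0$ as in Lemma 12, and put $s=\lceil b^{1-1/(2D)}\rceil$. Then $(1+b/s)^D\le2^D\sqrt b$, so (1) holds for large $\ell$.

Fix $K$ and $\theta$ as in Section 3. Neither depends on $n$. Build $W_i(\theta)$ from the base of Lemma 12, and put
$$H_{i,n}=V_i^{*2^{D+1}}=W_i(\theta)^{*2^{D+2}}.$$
This is computable in polynomial time by linear algebra.

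The space $W_i(\theta)^{*r}$ is spanned by words $fy_i^e$ with $f\in A^{*2^Dr}$ and $e<rs$. Its dimension is therefore at most $2^{D+3}r^2(s/b)\,n$. Take $r=2^{D+2}k$. Since $s/b\to0$ as $\ell\to\infty$, a large constant $\ell$ gives item 1.

For item 2, restricting a $(b,\varepsilon)$-base to a subset gives a $(b,\varepsilon)$-base. Automorphisms of $K$ preserve each subfield $K_j$. Hence $\sigma_i$ also takes bases to bases, and the elements $\sigma_i\theta_{i,\gamma}$ still satisfy (2). So the codes $\sigma_iH_{i,\bar n_i}|_{X_i}$ arise from another instance of the construction in Section 3. With $n_0=2^{D+1}/\varepsilon$, Propositions 5 and 10 apply. ∎

Below we use the following observation. A code of length $n$ and codimension at most $\eta n$ has a word of weight at least $(1-\eta)n$. One can be computed by prescribing the value $1$ on an information set.

**Proof of Theorem 2.** Apply Proposition 13 with exponent $k+1$ and $\eta=\delta$. For $H=H_{i,n}$, choose $u\perp H^{*(k+1)}$ of weight at least $(1-\delta)n$. Let $X=\operatorname{supp}u$ and $R=R_{i,n}=H|_X$.

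On $X$ we have $u*R^{*k}\subseteq R^\perp$. So if $R\subseteq C\subseteq R^{*k}$, then
$$C^\perp\subseteq R^\perp\qquad\text{and}\qquad C\subseteq u^{-1}*R^\perp.$$
Up to rescaling coordinates, each of the $2^D$ tuples thus consists of subcodes of the codes $R_{i,n_i}^\perp$. Item 2 of Proposition 13 finishes the proof. ∎

## 6. Every field and every length

Let $\mu=[K:F]$ and $\Gamma=\operatorname{Gal}(K/F)$. An $F$-linear isomorphism $\phi:K\to F^\mu$, applied coordinatewise, sends a code $E\subseteq K^X$ to a code $\phi(E)\subseteq F^{X\times[\mu]}$.

**Lemma 14.** Suppose $(\sigma_iE_i)_i$ is $\kappa$-hereditary for all $\sigma_1,\dots,\sigma_D\in\Gamma$. Then for any such isomorphisms $\phi_i$, the tuple $(\phi_i(E_i))_i$ is hereditary over $F$, with a constant depending only on $\kappa,\mu,D$.

*Proof.* Let $\widetilde E_i$ be the $K$-span of $\phi_i(E_i)$. Let $\Psi_i:K^\mu\to K^\Gamma$ be the $K$-linear map with $\Psi_i(\phi_i(\alpha))=(\sigma\alpha)_{\sigma\in\Gamma}$ for all $\alpha\in K$. It is invertible, by linear independence of automorphisms. Applied to each block, it maps $\widetilde E_i$ into $\bigoplus_\sigma\sigma E_i$. It is onto because the dimensions agree.

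Fix $I$ of size $d$ and $c\in\boxplus_{i\in I}\phi_i(E_i)$. Applying all the $\Psi_i$ turns $c$ into $\mu^d$ arrays
$$c_{\vec\sigma}\in\boxplus_{i\in I}\,\sigma_iE_i,\qquad\vec\sigma\in\Gamma^I.$$
Each has weight at most $|c|$, since a zero block of $c$ gives zero entries. Decompose each at cost at most $\kappa|c|$, and undo the maps $\Psi_i$. One $i$-line of length $n_i$ gives at most $\mu^{d-1}$ lines of length $\mu n_i$. We obtain a decomposition of $c$ with respect to $(\widetilde E_i)$ of cost at most $\mu^{2d}\kappa|c|$.

Now apply entrywise an $F$-linear map $K\to F$ that fixes $1$. This fixes $c$, sends $\widetilde E_i$ into $\phi_i(E_i)$, and does not increase the cost. So every subtuple is product-expanding, and Lemma 8(b) applies. ∎

A *parity extension* of $E\subseteq F^X$ is a code $\widehat E=\{(c,\lambda c):c\in E\}\subseteq F^{X\sqcup Y}$, where $\lambda$ is linear and $|Y|\le|X|$.

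**Lemma 15.** If the codes of a $\kappa$-hereditary tuple are replaced by parity extensions, the result is hereditary with a constant depending only on $\kappa$ and $D$.

*Proof.* It suffices to extend one code, say $E_1$. By Lemma 8(b), it then suffices to prove product expansion of each subtuple containing $\widehat E_1$. Let $c$ lie in its sum code.

The restriction of $c$ to $x_1\in X_1$ has a decomposition $(a_i)$ with respect to $(E_i)$ of cost at most $\kappa|c|$. Extend $a_1$ using $\lambda$, and extend the other $a_i$ by zero. The cost is now at most $2\kappa|c|$.

The remainder $r=c-\sum_ia_i$ lies in the sum code, is supported on $x_1\in Y$, and has weight at most $(1+2\kappa)|c|$. Since $\widehat E_1\cap F^Y=0$, there is a projection $P$ onto $\widehat E_1$ that kills $F^Y$. Then
$$r=(1-P)r\in\sum_{i\ne1}E_i^{(i)}.$$
Slicing decomposes $r$ at cost at most $\kappa|r|$. ∎

Fix coordinate maps $\phi,\phi'$ for a pair of trace-dual bases of $K/F$. Then $\langle\phi(x),\phi'(y)\rangle=\operatorname{Tr}\langle x,y\rangle$. Comparing dimensions gives, for every $K$-linear code $E$,
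$$\phi(E)^\perp=\phi'(E^\perp).\tag{6}$$

**Proof of Theorem 1.** Apply Proposition 13 with $k=2$ and $\eta=\delta/3<1/6$. Given $i$ and a large $n$, let $\bar n=\lfloor n/\mu\rfloor$ and $H=H_{i,\bar n}$. Choose $u\perp H^{*2}$ of weight at least $(1-\eta)\bar n$. Let $X=\operatorname{supp}u$ and $R=H|_X$, so that $u*R\subseteq R^\perp$. Put
$$L=\phi(u*R)\ \subseteq\ U=\phi(R^\perp).$$
By (6), $L^\perp=\phi'(u^{-1}*R^\perp)$. By Proposition 13, rescaling and Lemma 14, any choice of $U$ or $L^\perp$ in each direction gives a hereditary tuple. The constant is independent of the lengths.

It remains to make the length exactly $n$. The present length $n'=\mu|X|$ satisfies $(1-2\eta)n\le n'\le n$ for large $n$. Also $\dim L=n'-\dim U\le\eta n$. Therefore
$$h:=n-n'\le2\eta n\le(1-4\eta)n\le\dim U-\dim L.$$
Choose $v_1,\dots,v_h\in U$ independent modulo $L$. Choose $w_1,\dots,w_h\in L^\perp$ such that the matrix $(\langle v_j,w_l\rangle)$ is the identity. With $e_j$ the standard basis of $F^h$, define
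$$U_{i,n}=\{(c,\langle c,w_1\rangle,\dots,\langle c,w_h\rangle):c\in U\},$$
$$L_{i,n}=(L\times\{0\})+\operatorname{span}\{(v_j,e_j):j\in[h]\}.$$
Then $L_{i,n}\subseteq U_{i,n}$, with $\dim L_{i,n}\le3\eta n=\delta n$ and $\dim U_{i,n}\ge(1-\delta)n$. Moreover,
$$L_{i,n}^\perp=\{(c,-\langle c,v_1\rangle,\dots,-\langle c,v_h\rangle):c\in L^\perp\}.$$
So $U_{i,n}$ and $L_{i,n}^\perp$ are parity extensions of $U$ and $L^\perp$, and Lemma 15 applies. Every step is polynomial-time linear algebra over a fixed field. ∎

**Proof of Theorem 3.** Apply Proposition 13 with $k=2$ and $\eta=1/(2D)$, and put $H=\sum_iH_{i,n}$. Let $A$ be the $K$-span of the common base code. It is contained in each $H_{i,n}$, so
$$\dim(A*H)\le\sum_i\dim H_{i,n}^{*2}\le n/2.$$
Choose $u\perp A*H$ of weight at least $n/2$. Put $X=\operatorname{supp}u$ and $C=\phi((H|_X)^\perp)$.

We have $(H|_X)^\perp\subseteq(H_{i,n}|_X)^\perp$ for every $i$. So Proposition 13 and Lemma 14 show that $(C,\dots,C)$ is product-expanding with a constant independent of $n$.

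By (6), $C^\perp=\phi'(H|_X)$, which has length at most $\mu n$. Since $u*H|_X\subseteq(A|_X)^\perp$, its distance exceeds $\varepsilon n$. Since $A|_X\subseteq H|_X$ interpolates the largest colour class in $X$, its rate is at least $1/b$. ∎

## 7. Homological products

A binary matrix $\partial$ with $\partial^2=0$ defines a CSS code whose two types of checks are its rows and its columns. The code has $\dim(\ker\partial/\operatorname{im}\partial)$ logical qubits. Its distance is the least weight of a vector in $\ker\partial\setminus\operatorname{im}\partial$ or in $\ker\partial^\top\setminus\operatorname{im}\partial^\top$. The homological product of $\partial_1,\dots,\partial_D$ is $\partial=\sum_i\partial_i$, where $\partial_i$ acts in direction $i$ [BH].

**Proof of Corollary 4.** Apply Theorem 1 over $\mathbb F_2$, and put $\rho=1/\kappa$ and $r=\lfloor\delta n\rfloor$. Choose
$$L_{i,n}\subseteq B_i\subseteq Z_i\subseteq U_{i,n},\qquad\dim B_i=r,\quad\dim Z_i=n-r.$$
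Let $\partial_i$ have kernel $Z_i$ and image $B_i$.

The rows and columns of $\partial$ have weight at most $Dn$. By the Künneth formula, $\ker\partial=\bigotimes_iZ_i+\operatorname{im}\partial$, and the homology is $\bigotimes_i(Z_i/B_i)$. It has dimension $(n-2r)^D\ge(1-2\delta)^DN$.

Let $\pi_i:\mathbb F_2^n\to\mathbb F_2^n/B_i$ be the quotient map, and put $\pi=\bigotimes_i\pi_i$. Its kernel $\boxplus_iB_i$ contains $\operatorname{im}\partial$. Hence every $c\in\ker\partial\setminus\operatorname{im}\partial$ satisfies
$$0\ne\pi(c)\in\bigotimes_i(Z_i/B_i).\tag{7}$$

We show by induction on $D$ that (7) implies $|c|\ge(\rho n)^D$. The case $D=0$ is trivial. By (7),
$$c\in Z_1\boxplus B_2\boxplus\dots\boxplus B_D.$$
Take a decomposition $(a_i)$ with respect to this tuple, of cost at most $|c|/\rho$. Then $\pi(a_1)=\pi(c)$.

Choose a functional $\lambda$ on $\mathbb F_2^n/B_1$ with $(\lambda\otimes\mathrm{id})\pi(c)\ne0$. Apply $\lambda\pi_1$ to every $1$-line of $a_1$. The resulting array $c'$ satisfies (7) in the remaining $D-1$ directions, so
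$$(\rho n)^{D-1}\le|c'|\le\|a_1\|_1/n\le|c|/(\rho n).$$

The same argument applies to $\partial^\top$, because $\ker\partial_i^\top=B_i^\perp\subseteq L_{i,n}^\perp$. ∎
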